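# Probabilistic well-posedness of the Korteweg–de Vries equation below $H^{-1}$, up to and beyond variance blowup

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Korteweg–de Vries equation (KdV) on the circle with Gaussian initial data rougher than $H^{-1}$, where the deterministic problem is ill-posed. We prove almost sure global well-posedness for data of any regularity above $-\frac54$. This is the threshold for variance blowup, and we show that it is sharp. At and below it, solutions whose data are multiplied by a suitable vanishing constant converge in law, as space-time distributions, to the solution of KdV with *white noise initial data*. For regularity above $-\frac43$, we also obtain almost sure convergence under an additive renormalization, which weakens neither the data nor the nonlinearity.

## 1. Introduction

### 1.1. Overview

Since Bourgain's work [Bo], randomization has been used to solve dispersive equations at regularities where they are deterministically ill-posed. The probabilistic scaling of Deng, Nahmod, and Yue [DNY] predicts how far this can go, but for some equations the variance of the second Picard iterate becomes infinite earlier.

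Following Hairer [H], Li, Li, Oh, and Tzvetkov [LLOT] went beyond this *variance blowup* for the Benjamin–Bona–Mahony equation (BBM). They showed that data multiplied by a vanishing constant produce a stochastic forcing in the limit. The quadratic wave equation is treated in [LLLOT]. Forlano [F] proved almost sure global well-posedness of BBM up to variance blowup, and Oh and Tzvetkov [OT] interpreted the results beyond it as probabilistic ill-posedness.

In both models the Duhamel integral gains a derivative, and the solution is a finite expansion plus a smoother remainder. In this paper we treat KdV, the equation that BBM was designed to replace. Its nonlinearity loses a derivative, and its flow is not locally uniformly continuous below $H^{-1/2}$ [CCT]. We find the exact threshold for probabilistic well-posedness (Theorem 1.1 and Corollary 1.3) and describe the dynamics beyond it (Theorems 1.2 and 1.4).

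### 1.2. Korteweg–de Vries equation

Consider
$$\partial_tu=-\partial_x^3u+6u\partial_xu,\qquad (t,x)\in\mathbb R\times\mathbb T,\quad \mathbb T=\mathbb R/2\pi\mathbb Z,\tag{1.1}$$
for real $u$ of mean zero. Kappeler and Topalov [KT] proved that the solution map $f\mapsto U[f]$ extends continuously from smooth data to a map $H^{-1}\to C(\mathbb R;H^{-1})$; see also Killip and Vişan [KV]. Molinet [Mo] showed that there is no continuous extension to $H^s$ for $s<-1$, even with values in space-time distributions.

We take the initial data
$$u_0=\sum_{n\ne0}\frac{g_n}{|n|^\alpha}e_n,\qquad e_n(x)=e^{inx},\tag{1.2}$$
where $\{g_n\}_{n\ge1}$ are independent standard complex Gaussians and $g_{-n}=\overline{g_n}$. Almost surely, $u_0\in H^s$ exactly when $s<\alpha-\frac12$. The deterministic theory therefore covers $\alpha>-\frac12$. The probabilistic results [QV, O1, O2] lie within this range.

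Let $\mathbf P_N$ be the projection onto $\{|n|\le N\}$, let $\Pi$ be the projection onto non-zero frequencies, and put $S(t)=e^{-t\partial_x^3}$. With $X=\partial_x^{-1}\mathbf P_Nu_0$, a classical computation gives the second Picard iterate as $Z_N(t)=\Pi(S(t)X)^2-S(t)\Pi X^2$. Hence, for $k\ne0$,
$$\mathbb E|\widehat Z_N(t,k)|^2=2\sum_{0<|n|,|k-n|\le N}\frac{|e^{3itkn(k-n)}-1|^2}{|n|^{2\gamma}|k-n|^{2\gamma}},\qquad\gamma:=\alpha+1 .$$
The integral of this over a time interval diverges as $N\to\infty$ exactly when $\alpha\le-\frac34$.

Our first result covers the whole range before this variance blowup. By a *cutoff* we mean an even, finitely supported function $\chi:\mathbb Z\to[-1,1]$. The space $C(\mathbb R;H^s)$ carries the compact-open topology.

**Theorem 1.1.** *Let $-\frac34<\alpha\le-\frac12$ and $s<\alpha-\frac12$.*

(i) *Almost surely, $U[\lambda\mathbf P_Nu_0]$ converges in $C(\mathbb R;H^s)$ as $N\to\infty$, uniformly in $\lambda\in[0,1]$. The limit $u$ for $\lambda=1$ satisfies $u(0)=u_0$, and $u(t)\notin H^{-1}$ for every $t$.*

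(ii) *For any cutoffs $\chi_j$ tending to $1$ pointwise, $U[\chi_j(D)u_0]$ converges in probability in $C(\mathbb R;H^s)$ to the same $u$.*

No renormalization is involved. As in [KT, KV], a solution is understood as the unique limit of smooth solutions. The uniformity in $\lambda$ shows that, almost surely, $U[\lambda_N\mathbf P_Nu_0]\to0$ for every positive sequence $\lambda_N\to0$. This is the *continuity at the origin* required in the definition of probabilistic well-posedness in [OT]. To our knowledge, Theorem 1.1 is the first well-posedness result for (1.1) with data outside $H^{-1}(\mathbb T)$.

### 1.3. Renormalization of KdV beyond variance blowup

For $\alpha\le-\frac34$, set
$$C_N=\Big(2\sum_{0<|n|\le N}|n|^{-4\gamma}\Big)^{-1/4},$$
which tends to $0$. Let $\zeta$ be the mean-zero white noise, that is, (1.2) with $\alpha=0$. Let $\mathcal H=H^{-1}_{\rm loc}(\mathbb R;H^{-2}(\mathbb T))$.

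**Theorem 1.2.** *Let $\alpha\le-\frac34$ and $\lambda>0$, and let $f$ be smooth, real, and of mean zero. Then $U[f+\lambda C_N\mathbf P_Nu_0]$ converges in law in $\mathcal H$ to $U[f+\lambda^2\zeta]$.*

For BBM the new noise appears as a forcing. For KdV the equation is unchanged, and the noise is created in an initial layer. When $f=0$, data tending to zero as distributions generate the stationary white noise solution of [QV, O1]. Because of the jump at $t=0$, the convergence cannot hold in $C([0,T];H^s)$ for any $s$.

Theorem 1.2 shows that continuity at the origin fails for every $\alpha\le-\frac34$. So does Theorem 1.1 (ii).

**Corollary 1.3.** *Let $\alpha\le-\frac34$. There are cutoffs $\chi_j\to1$ such that $u_j=U[\chi_j(D)u_0]$ satisfies*
$$\sup_{0\le t\le1/j}|\widehat u_j(t,1)|\longrightarrow\infty\quad\text{almost surely}.$$

The initial layer can instead be removed by a counterterm in the data.

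**Theorem 1.4.** *Let $-\frac56<\alpha\le-\frac34$. Almost surely, for any cutoffs $\chi_j\to1$, the solutions*
$$U\big[\chi_j(D)u_0+\Pi(\partial_x^{-1}\chi_j(D)u_0)^2\big]$$
*converge in $\mathcal H$ to a limit independent of $\{\chi_j\}$.*

The two renormalizations in [LLOT] send either the data or the coupling constant to zero. Theorem 1.4 does neither.

We now outline the proof. We write $u=\partial_xr+\Pi r^2$ (the Miura transform), where $r$ solves a renormalized modified KdV equation. The Birkhoff coordinates of Kappeler and Molnar [KM] control $r$ in Fourier–Lebesgue spaces. The difficulty is to define $\Pi r(t)^2$, since $r(t)\notin L^2$ and its Fourier coefficients are neither Gaussian nor independent.

The key step is Proposition 3.5. It shows that the flow is Lipschitz along directions which nearly preserve the moduli of the Fourier coefficients. Consequently, the high-frequency part of $\widehat{r^2}(t,k)$ has a small Lipschitz constant as a function of the phases $\arg g_n$. A translation by $\pi/k$ reverses its sign, so concentration of measure forces it to be small. Beyond variance blowup, we use oscillation in time instead (Proposition 3.6).

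**Remark 1.5.** The closest deterministic result is due to Chapouto, Correia, and Ramos [CCR]. They solve a *gauged* KdV equation on $\mathbb R$ for small data below the $H^{-1}$-scale. Their gauge cannot be undone in that range.

**Remark 1.6.** The number $-\frac56$ comes from stopping a normal form at third order, and we do not claim that it is optimal. We also do not prove that the particular sequence $U[\mathbf P_Nu_0]$ diverges for $\alpha\le-\frac34$.

## 2. Preliminaries

### 2.1. Notations

We write $\int$ for the normalized integral over $\mathbb T$. We set $\langle f,g\rangle=\int\bar fg$, $\langle n\rangle=1+|n|$, and $\|f\|_{\mathcal FL^p}=\|\widehat f\|_{\ell^p}$. For $0<\sigma<\frac12$, let
$$\mathcal K_R^\sigma=\{\varphi\in C^\infty(\mathbb T;\mathbb C):|\widehat\varphi(n)|\le R\langle n\rangle^{-\sigma}\text{ for all }n\}.$$
This set is convex, and it is relatively compact in $\mathcal FL^p$ for $p>1/\sigma$. Unless stated otherwise, implicit constants may depend on $R$ and on the exponents.

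For $k\ne0$ and dyadic $M\ge2|k|$, put
$$Q_{M,k}(r)=\sum_{M\le|n|<2M}\widehat r(n)\widehat r(k-n).$$
Then
$$\widehat{r^2}(k)=\sum_{|n|<M}\widehat r(n)\widehat r(k-n)+\sum_{M'\ge M\text{ dyadic}}Q_{M',k}(r).\tag{2.1}$$
On $\mathcal K_R^\sigma$, the first sum is $O(M^{1-2\sigma})$ by the Cauchy–Schwarz inequality.

### 2.2. Deterministic tools

We use the standard product estimates
$$\|fg\|_{H^s}\lesssim\|f\|_{H^{3/5}}\|g\|_{H^s}\ \ (|s|\le\tfrac35),\qquad\|fg\|_{H^{-3/5}}\lesssim\|f\|_{H^{-2/5}}\|g\|_{H^{2/5}},\tag{2.2}$$
$$\|fg\|_{H^{-\sigma}}\lesssim\|f\|_{W^{-1/4,\infty}}\|g\|_{H^\sigma}\ \ (\sigma>\tfrac14).\tag{2.3}$$

Let $\mathcal S_t$ be the global flow, on smooth complex-valued functions, of
$$\partial_t\varphi=-\partial_x^3\varphi+6\Big(|\varphi|^2-\int|\varphi|^2\Big)\partial_x\varphi-6\Big(\int\bar\varphi\,\partial_x\varphi\Big)\varphi.\tag{2.4}$$
This flow is Hamiltonian, so its differential preserves $\operatorname{Im}\langle\cdot,\cdot\rangle$. It preserves real functions, for which the last term vanishes. Miura's identity and a Galilean transformation give, for smooth real $r$,
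$$U[\mathcal M(r)](t)=\mathcal M(\mathcal S_tr),\qquad\mathcal M(r):=\partial_xr+\Pi r^2.\tag{2.5}$$

Let $\Delta(\mu)$ be the trace of the monodromy matrix of the Zakharov–Shabat system
$$y_1'=\tfrac{i\mu}2y_1+\varphi y_2,\qquad y_2'=-\tfrac{i\mu}2y_2+\bar\varphi y_1.\tag{2.6}$$
The zeros $\cdots<\mu_n^-\le\mu_n^+<\mu_{n+1}^-\le\cdots$ of $\Delta^2-4$ are real and continuous in $\varphi\in L^2$, and $\mu_n^\pm=n$ at $\varphi=0$. The actions are
$$I_n=\frac1{4\pi^2}\oint\frac{\mu\,\Delta'(\mu)}{\sqrt{\Delta^2(\mu)-4}}\,d\mu,\tag{2.7}$$
where the contour encloses the gap $[\mu_n^-,\mu_n^+]$ and no other. The root is analytic off the gaps, continuous in $\varphi$, and equal to $-2i\sin\pi\mu$ at $\varphi=0$.

The next lemma contains all that we take from the inverse spectral theory. Part (i) is from Grébert and Kappeler [GK]. Parts (ii) and (iii) are Theorems 2 and 3 of [KM], where the extension in (ii) is credited to Molnar. We have rescaled the period and normalized $d\Phi(0)$ to be the Fourier transform. In the notation of [KM], (2.4) has Hamiltonian $H_4-6H_1H_2$, and $\omega_n-n^3$ corresponds to $\omega_n^{(4)\star}$.

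**Lemma 2.1.** (i) *There is a real analytic diffeomorphism $\Phi=(z_n)_{n\in\mathbb Z}:L^2\to\ell^2$ with $|z_n|^2=I_n$, whose differential preserves $\operatorname{Im}\langle\cdot,\cdot\rangle$. For each $j\in\mathbb N$, it maps $H^j$ diffeomorphically onto $\ell^2(\langle n\rangle^{2j})$. The function $\Delta$ depends on $\varphi$ only through the actions.*

(ii) *For $2<p<\infty$, $\Phi$ extends to a real analytic injective local diffeomorphism $\mathcal FL^p\to\ell^p$.*

(iii) *For smooth $\varphi$, we have $z_n(\mathcal S_t\varphi)=e^{it\omega_n(\varphi)}z_n(\varphi)$, where the $\omega_n$ are real functions of the actions. For $2<p<\infty$, the map $\varphi\mapsto\big(\langle n\rangle^{-1}(\omega_n-n^3)\big)_n$ extends to a real analytic map $\mathcal FL^p\to\ell^{p/2}$.*

Let $1/\sigma<p<\infty$. By compactness, the maps in (ii) and (iii), their differentials, and $(d\Phi)^{-1}$ are bounded on $\mathcal K_R^\sigma$. For the same reason, $\Phi$ is bi-Lipschitz there.

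Define $G_n=G_n(\varphi)$ by $dI_n[v]=2\operatorname{Re}\langle v,G_n\rangle$. Part (i) gives
$$(d\Phi)^{-1}\big[(ic_nz_n)_n\big]=i\sum_nc_nG_n\quad\text{in }L^2,\tag{2.8}$$
whenever the $c_n$ are real and $(c_nz_n)_n\in\ell^2$.

### 2.3. Probabilistic tools

We use the Skorokhod representation theorem and the Wiener chaos estimate $\|F\|_{L^q(\Omega)}\le(q-1)\|F\|_{L^2(\Omega)}$, valid for $q\ge2$ and polynomials $F$ of degree at most two in Gaussian variables. We also need concentration of measure.

**Lemma 2.2.** *Give $\mathbb T^N$ its Euclidean metric and uniform probability measure. If two Borel sets $A_\pm$ are at distance at least $d$, then $\mathbb P(A_+)\mathbb P(A_-)\le e^{-d^2/8\pi}$.*

*Proof.* For the standard Gaussian measure on $\mathbb R^N$, the inequality holds with $e^{-d^2/4}$ on the right [Ma]. The uniform measure is its image under $2\pi$ times the normal distribution function, applied to each coordinate. This map is $\sqrt{2\pi}$-Lipschitz. ∎

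## 3. On the modified KdV flow

This section is deterministic, and $0<\sigma<\frac12$ throughout.

### 3.1. A priori bounds

For $\theta\in\mathbb R^{\mathbb Z}$, write $\varphi^\theta=\Phi^{-1}\big((e^{i\theta_n}z_n(\varphi))_n\big)$. Thus $\mathcal S_t\varphi=\varphi^\theta$ for some $\theta\in[-\pi,\pi]^{\mathbb Z}$.

**Proposition 3.1.** *For every $R$ there is $R'$ such that $\varphi^\theta\in\mathcal K_{R'}^\sigma$ for all $\varphi\in\mathcal K_R^\sigma$ and all $\theta$.*

The proof follows the idea of Killip, Vişan, and Zhang [KVZ], with the shifted spectral parameter of Oh and Wang [OW]. We work with the Riccati equations
$$m'=i\mu m+\varphi-\bar\varphi m^2,\qquad\widetilde m'=-i\mu\widetilde m+\bar\varphi-\varphi\widetilde m^2,\tag{3.1}$$
because they will also give pointwise bounds on $\widehat G_n$.

For $\kappa\in\mathbb N$ and $a,\nu\in\mathbb Z$, set
$$[f]_a=\Big(\frac1\kappa\sum_{\kappa a\le j<\kappa(a+1)}|\widehat f(j)|^2\Big)^{1/2},\qquad\|f\|_{\sigma,\kappa}=\sup_a\langle a\rangle^\sigma[f]_a,$$
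$$w_\nu(a)=\langle|a|-|\nu|\rangle^{-\sigma},\qquad W_\nu(a)=\frac{w_\nu(a)}{\langle a\rangle},\qquad\epsilon_\nu=\frac{\log(2+|\nu|)}{\langle\nu\rangle^\sigma}.$$
We also put $\|f\|_w=\sup_a[f]_a/w_\nu(a)$ and $\|f\|_W=\kappa\sup_a[f]_a/W_\nu(a)$.

**Lemma 3.2.** *Let $n=\kappa\nu$. Suppose that either $\mu=n+i\kappa$, or $\kappa=1$ and $\frac14<|\mu-n|<\frac34$. Let $\varphi$ be smooth, put $\rho=\|\varphi\|_{\sigma,\kappa}$, and assume $\rho\epsilon_\nu\le c_0$. Then (3.1) has smooth periodic solutions with $|m|,|\widetilde m|\le\frac12$, depending analytically on $(\varphi,\bar\varphi,\mu)$. The quantity $A(\mu)=\int\bar\varphi m$ satisfies*
$$\Delta=2\cosh(2\pi A-i\pi\mu),\tag{3.2}$$
$$|A|\lesssim\rho^2\epsilon_\nu\langle\nu\rangle^{-\sigma},\qquad\Big|A-\sum_j\frac{|\widehat\varphi(j)|^2}{i(j-\mu)}\Big|\lesssim\rho^4\langle\nu\rangle^{-2\sigma},\tag{3.3}$$
$$\frac{\partial A}{\partial\bar\varphi}=e_n\sum_{l\ge0}\Gamma_l,\qquad\|\Gamma_l\|_W\le C\rho(C\rho\epsilon_\nu)^{2l},\tag{3.4}$$
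*where $\Gamma_l$ is homogeneous of degree $2l+1$. All constants depend only on $\sigma$, and $Cc_0\le\frac12$.*

*Proof.* **• Step 1: the weights.** Dropping the index $\nu$, we claim that
$$\sum W\lesssim\epsilon,\qquad w*W\lesssim\epsilon w,\qquad W*W\lesssim\epsilon W.\tag{3.5}$$
The first bound follows by splitting the sum at $|a|=|\nu|/2$ and $|a|=2|\nu|$.

For the second, fix $a$ and put $d=\langle|a|-|\nu|\rangle$. In $\sum_bw(a-b)W(b)$, the terms with $\langle|a-b|-|\nu|\rangle\ge d/2$ contribute $O(\epsilon d^{-\sigma})$. There are $O(d)$ other values of $b$, and they satisfy $|b|\ge d/2$. Over any $O(d)$ integers, $\sum w\lesssim d^{1-\sigma}$ and $\sum w^2\lesssim d^{1-2\sigma}$. Those values with $|b|\le|\nu|/2$ therefore contribute $O(\langle\nu\rangle^{-\sigma}d^{-\sigma})$. The rest contribute $O(d^{1-2\sigma}/\max(d,\langle\nu\rangle))$, which is no larger.

The third bound follows from the second and $\langle a\rangle\le\langle b\rangle+\langle a-b\rangle$.

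By Young's inequality, $[fh]_a\le\kappa\sum_{b+c\in\{a-1,a\}}[f]_b[h]_c$. Hence (3.5) gives
$$\|fh\|_w\lesssim\epsilon\|f\|_w\|h\|_W,\qquad\|h\widetilde h\|_W\lesssim\epsilon\|h\|_W\|\widetilde h\|_W,$$
$$\|h\|_{\mathcal FL^1}\lesssim\epsilon\|h\|_W,\qquad\Big|\int fh\Big|\lesssim\epsilon\langle\nu\rangle^{-\sigma}\|f\|_w\|h\|_W.$$

**• Step 2: the fixed point.** Put $\psi=e_{-n}\varphi$, $m=e_nh$, and $\widetilde m=e_{-n}\widetilde h$. Then (3.1) reads
$$h=T_+(\psi-\bar\psi h^2),\qquad\widetilde h=T_-(\bar\psi-\psi\widetilde h^2),\qquad T_\pm=(\partial_x\mp i(\mu-n))^{-1}.$$
We have $\|\psi\|_w+\|\bar\psi\|_w\lesssim\rho$ and $\|T_\pm f\|_W\lesssim\|f\|_w$. For small $\rho\epsilon$, the contraction principle gives solutions, analytic in the parameters, with
$$\|h\|_W+\|\widetilde h\|_W\lesssim\rho,\qquad\|h-T_+\psi\|_W\lesssim\rho^3\epsilon^2.$$
They are continuous, hence smooth by (3.1). Since $\epsilon^3\lesssim\langle\nu\rangle^{-\sigma}$, we obtain (3.3).

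The function $(m,1)\exp\int_0^x(\bar\varphi m-\frac{i\mu}2)\,dx'$ solves the trace-free system (2.6). Its Floquet multiplier is $e^{2\pi A-i\pi\mu}$, which proves (3.2).

**• Step 3: the gradient.** By (3.1), the function $y=\widetilde m/(1-m\widetilde m)$ satisfies $y'=-i\mu y+\bar\varphi(1+2my)$. Varying the equation for $m$ then gives
$$(y\,\delta m)'=\bar\varphi\,\delta m+y(\delta\varphi-m^2\delta\bar\varphi).$$
Integrating over $\mathbb T$, we find
$$\partial A/\partial\bar\varphi=m+ym^2=e_nh(1-h\widetilde h)^{-1}.$$
Now replace $(\psi,\bar\psi)$ by $(\xi\psi,\xi\bar\psi)$, where $\xi\in\mathbb C$ and $|\xi|\le c/(\rho\epsilon)$. The function $h(1-h\widetilde h)^{-1}$ is odd and analytic in $\xi$, with $W$-norm $O(|\xi|\rho)$. Cauchy's estimates give (3.4), after decreasing $c_0$. ∎

*Proof of Proposition 3.1.* We may take $\theta$ bounded. The path $\varphi^{\tau\theta}$, $0\le\tau\le1$, is continuous in every $H^j$, and $\Delta$ is constant along it. Put $\rho(\tau)=\|\varphi^{\tau\theta}\|_{\sigma,\kappa}$. Since $\sigma<\frac12$, we have $\rho(0)\le C_\sigma R\kappa^{-\sigma}$.

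While $\rho$ stays small, $A(\kappa\nu+i\kappa)$ is continuous in $\tau$, hence constant by (3.2). For this value of $\mu$, the real part of the sum in (3.3) is
$$\sum_j\frac{\kappa|\widehat\varphi(j)|^2}{\kappa^2+(j-\kappa\nu)^2}\sim\sum_a\frac{[\varphi]_a^2}{\langle a-\nu\rangle^2}.$$
Multiplying by $\langle\nu\rangle^{2\sigma}$ and taking the supremum in $\nu$, we get
$$\rho(\tau)^2\le C_\sigma\big(\rho(0)^2+\rho(\tau)^4\big).$$
For large $\kappa=\kappa(R,\sigma)$, a continuity argument gives $\rho(1)\le1$. The claim follows with $R'=C\kappa^{\frac12+\sigma}$. ∎

### 3.2. Expansion of the actions

With $f=\widehat\varphi$, define $G_n^{(3)}$ by
$$\widehat G_n^{(3)}(j)=-\sum_{a,b\ne0}\frac{\delta_{n,j+a}+\delta_{n,j+b}-\delta_{n,j+a+b}-\delta_{n,j}}{ab}\,f_{j+a}f_{j+b}\overline{f_{j+a+b}}.\tag{3.6}$$

**Lemma 3.3.** *For $\varphi\in\mathcal K_R^\sigma$ and all $n,j$, we have*
$$|z_n|\lesssim\langle n\rangle^{-\sigma},\qquad|\widehat G_n^{(3)}(j)|\lesssim\epsilon_n^2W_n(j-n).$$
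*Moreover, there is $n_0=n_0(R,\sigma)$ such that, for $|n|\ge n_0$,*
$$|\widehat G_n(j)-\delta_{n,j}f_n-\widehat G_n^{(3)}(j)|\lesssim\epsilon_n^4W_n(j-n).$$

*Proof.* Take $\kappa=1$. For large $|n|$, Lemma 3.2 applies to $\tau\varphi$ for all $0\le\tau\le1$, and $A$ is small on the circle $|\mu-n|=\frac12$. By (3.2), $\Delta^2-4$ does not vanish on this circle. By continuity in $\tau$, the circle encloses exactly the $n$th gap, and the root in (2.7) equals $2\sinh(2\pi A-i\pi\mu)$ on it. Integration by parts gives
$$I_n=-\frac1{2\pi}\oint_{|\mu-n|=1/2}A(\mu)\,d\mu.\tag{3.7}$$
This operation sends $1/(i(j-\mu))$ to $\delta_{n,j}$. Thus $I_n=|f_n|^2+O(\langle n\rangle^{-2\sigma})$ by (3.3).

Next, put $(j_1,j_2,j_3,j_4)=(j+a,\,j+a+b,\,j+b,\,j)$ and $x_l=j_l-\mu$. After symmetrization in $j_2$ and $j_4$, the quartic part of $A$ is
$$-\frac i2\sum_{j,a,b}\frac{x_2+x_4}{x_1x_2x_3x_4}f_{j_1}f_{j_3}\overline{f_{j_2}f_{j_4}}.$$
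If $ab=0$, the fraction equals $\partial_\mu(x_1x_3)^{-1}$ and does not contribute to (3.7). Otherwise it equals $-(ab)^{-1}(x_1^{-1}+x_3^{-1}-x_2^{-1}-x_4^{-1})$. Differentiating in $\bar\varphi$ shows that (3.6) is the cubic part of $G_n$.

All three bounds now follow for $|n|\ge n_0$, using (3.4). The first extends to all $n$ by compactness. The second extends by homogeneity, because $n_0=0$ is admissible for small $R$. ∎

**Lemma 3.4.** *Let $1/\sigma<p<\infty$. There is $\vartheta>0$ such that, for $\varphi,\psi\in\mathcal K_R^\sigma$ and $|t|,|t'|\le T$,*
$$\|\mathcal S_t\varphi-\mathcal S_{t'}\psi\|_{\mathcal FL^p}\lesssim_T\big(\|\varphi-\psi\|_{\mathcal FL^p}+|t-t'|\big)^\vartheta.$$

*Proof.* Let $d$ be the quantity in parentheses. Split the frequencies at $|n|=K\ge1$. Lemma 2.1 and the bound on $|z_n|$ give
$$\|\Phi(\mathcal S_t\varphi)-\Phi(\mathcal S_{t'}\psi)\|_{\ell^p}\lesssim_TK^3d+K^{\frac1p-\sigma}.$$
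Optimize in $K$, and use that $\Phi$ is bi-Lipschitz on $\mathcal K_{R'}^\sigma$. ∎

### 3.3. The linearized flow

**Proposition 3.5.** *Let $\frac14<\sigma<\frac12$. For $\varphi\in\mathcal K_R^\sigma$ and smooth $v$,*
$$\|d\mathcal S_t(\varphi)v\|_{\mathcal FL^{4/3}}\lesssim\langle t\rangle\Big(\|v\|_{H^\sigma}+\big\|\langle n\rangle\operatorname{Re}\big(\overline{\widehat\varphi(n)}\,\widehat v(n)\big)\big\|_{\ell^2_n}\Big).$$

*Proof.* We argue by duality, so that Lemma 2.1 is needed only for $p=4$. Let $h$ be smooth with $\|h\|_{\mathcal FL^4}\le1$. Put $\psi=\mathcal S_t\varphi$ and $h_0=d\mathcal S_{-t}(\psi)h$. Differentiating $z_n(\mathcal S_{-t}\psi)=e^{-it\omega_n(\psi)}z_n(\psi)$ and using (2.8), we get
$$h_0=b-it\sum_nc_nG_n(\varphi),$$
where
$$b=d\Phi(\varphi)^{-1}e^{-it\omega}d\Phi(\psi)h,\qquad c_n=d\omega_n(\psi)h.$$
Proposition 3.1 and Lemma 2.1 give $\|b\|_{\mathcal FL^4}+\|\langle n\rangle^{-1}c_n\|_{\ell^2}\lesssim1$. Since the flow is symplectic,
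$$|\operatorname{Im}\langle d\mathcal S_t(\varphi)v,h\rangle|=|\operatorname{Im}\langle v,h_0\rangle|\lesssim\|v\|_{\mathcal FL^{4/3}}+|t|\,\big\|\langle n\rangle\operatorname{Re}\langle v,G_n\rangle\big\|_{\ell^2}.$$

We have $H^\sigma\subset\mathcal FL^{4/3}$. The terms with $|n|<n_0$ are $O(\|v\|_{\mathcal FL^4})$ by Lemma 2.1. In view of Lemma 3.3, it remains to show that the matrix
$$K_{nj}=\langle n\rangle\epsilon_n^2\,W_n(j-n)\langle j\rangle^{-\sigma}$$
is bounded on $\ell^2$. Note that
$$W_n(j-n)\le\frac{\langle j\rangle^{-\sigma}+\langle j-2n\rangle^{-\sigma}}{\langle j-n\rangle}.\tag{3.8}$$

If $|j-n|\le|n|/2$, then $K_{nj}\lesssim\langle n\rangle^{1-4\sigma}\log^2(2+|n|)\langle j-n\rangle^{-1}$. Schur's test applies because $4\sigma>1$. Otherwise,
$$K_{nj}\lesssim\epsilon_n^2\langle j\rangle^{-\sigma}\big(\langle j\rangle^{-\sigma}+\langle j-2n\rangle^{-\sigma}\big),$$
which is square summable in $(n,j)$ for the same reason. ∎

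### 3.4. Time averages

**Proposition 3.6.** *Let $\frac16<\sigma\le\frac15$. The map $r_0\mapsto U[\mathcal M(r_0)]\in\mathcal H$ is uniformly continuous, for the $\mathcal FL^6$ distance, on the real elements of $\mathcal K_R^\sigma$.*

We first compare the flow with the rotation of the Fourier coefficients. In positive regularity, a first-order comparison of this kind is due to Kappeler, Schaad, and Topalov [KST]. We use the standard cubic normal form correction
$$B(f,g,h)_j=\sum_{a,b\ne0}\frac{f_{j+a}\,g_{j+b}\,\overline{h_{j+a+b}}}{ab},\qquad B(f)=B(f,f,f).$$

For finite $p_1,p_2,p_3$, it satisfies
$$B:\ell^{p_1}\times\ell^{p_2}\times\ell^{p_3}\to\ell^q\quad\text{if}\quad\tfrac1q<\tfrac1{p_1}+\tfrac1{p_2}+\tfrac1{p_3}\le1.\tag{3.9}$$
Indeed, a kernel in $\ell^1(\mathbb Z^2)$ would give Hölder's exponents, and a bounded kernel would give $\ell^1\times\ell^1\times\ell^\infty\to\ell^\infty$. The kernel $1/(ab)$ lies in $\ell^{1+\varepsilon}$ for every $\varepsilon>0$, so (3.9) follows by multilinear interpolation.

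Write $O_\beta$ for a sequence that is bounded in $\ell^q$, uniformly in $\varphi$ and $\theta$, for each $q$ with $1/q<\beta$.

**Lemma 3.7.** *Let $\sigma\le\frac15$, $\varphi\in\mathcal K_R^\sigma$, and $f=\widehat\varphi$. Then*
$$\widehat{\varphi^\theta}=e^{i\theta}f+O_{3\sigma}=e^{i\theta}f+e^{i\theta}B(f)-B(e^{i\theta}f)+O_{5\sigma}.$$

*Proof.* We may assume $|\theta_n|\le\pi$. Let $F(\tau)=\widehat{\varphi^{\tau\theta}}$, which is $O_\sigma$ by Proposition 3.1. By (2.8), $\partial_\tau F=i\sum_n\theta_n\widehat G_n(\varphi^{\tau\theta})$.

For $l=1,2$ and every $\varepsilon>0$, (3.8) gives
$$\sum_n\epsilon_n^{2l}W_n(j-n)\lesssim\langle j\rangle^{-(2l+1)\sigma+\varepsilon}.$$
Here the term $\langle j-2n\rangle^{-\sigma}$ matters only when $|j-2n|\le|j|/2$, and then $|n|\sim|j-n|\sim|j|$. For $|n|<n_0$, the functional $dI_n$ is uniformly bounded on $\mathcal FL^p$ for each large finite $p$. Hence $\widehat G_n$ is bounded in every $\ell^q$ with $q>1$. Lemma 3.3 now yields
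$$\partial_\tau F=i\theta F+O_{3\sigma}=i\theta F+i\sum_n\theta_n\widehat G_n^{(3)}+O_{5\sigma}.$$

The first equality proves the first claim. Together with (3.9), it also gives
$$\partial_\tau B(F)_j=i\sum_{a,b\ne0}\frac{\theta_{j+a}+\theta_{j+b}-\theta_{j+a+b}}{ab}F_{j+a}F_{j+b}\overline{F_{j+a+b}}+O_{5\sigma}.$$
By (3.6), we conclude that
$$\partial_\tau(F+B(F))=i\theta(F+B(F))+O_{5\sigma}.$$
Integrate over $[0,1]$, and note that $B(F(1))=B(e^{i\theta}f)+O_{5\sigma}$ by the first claim and (3.9). ∎

*Proof of Proposition 3.6.* Put $r(t)=\mathcal S_tr_0$. We claim that there is $\delta>0$ such that
$$\Big|\int_{\mathbb R}\eta(t)Q_{M,k}(r(t))\,dt\Big|\lesssim M^{-\delta}\|\eta\|_{W^{1,1}}\tag{3.10}$$
for all $\eta\in C_c^\infty(\mathbb R)$, $k\ne0$, and $M\ge2|k|$.

Assume this for the moment. By (2.1) and (2.5), the $k$th Fourier coefficient of $U[\mathcal M(r_0)]$ is $O(|k|^{1-\sigma})$ in $H^{-1}_{\rm loc}(\mathbb R)$. So, up to a uniformly small error in $\mathcal H$, we may keep only finitely many $k$, and finitely many $n$ in (2.1). What remains is uniformly continuous by Lemma 3.4. This proves the proposition.

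We turn to (3.10), with $\|\eta\|_{W^{1,1}}=1$. Let $f=\widehat r_0$, $L=e^{it\omega}f$, and $E=\widehat r(t)-L$. By Lemma 2.1, $\omega_n=n^3+O(\langle n\rangle)$. All sums in $n$ below are over subsets of
$$\Lambda=\{n:M/2\le|n|,|k-n|\le3M\}.$$
This set is symmetric under $n\mapsto k-n$, so it suffices to treat one of the two mixed terms.

By Lemma 3.7, $E$ is bounded in $\ell^q$ for some $q<2$. Also $|E_n|\lesssim M^{-\sigma}$ on $\Lambda$. Hence the terms $E_nE_{k-n}$ contribute $O(M^{-\sigma(2-q)})$. By Hölder's inequality, the $O_{5\sigma}$ part of $E$, paired with $L$, contributes $O(M^{1-6\sigma+\varepsilon})$.

The terms $(L+e^{it\omega}B(f))_nL_{k-n}$ have bounded amplitude. Their time frequency is
$$\omega_n+\omega_{k-n}=k(3n^2-3nk+k^2)+O(M),$$
which has size $\gtrsim M^2$ for large $M$. They contribute $O(M^{-1})$.

It remains to treat $B(L)_nL_{k-n}$. Its contribution is at most
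$$\sum_{n\in\Lambda}\sum_{a,b\ne0}\frac{|f_{n+a}f_{n+b}f_{n+a+b}f_{k-n}|}{|ab|}\min\big(1,|\Theta|^{-1}\big),$$
where
$$\Theta=k(3n^2-3nk+k^2)-3ab(2n+a+b)+O(M+|a|+|b|).$$
We use the fact that a quadratic polynomial whose leading coefficient has modulus at least $1$ is $O(K)$ at only $O(\sqrt K)$ integers, for $K\ge1$.

**• Case 1: $|a|,|b|\le M/8$.** The numerator is $O(M^{-4\sigma})$. For fixed $a$ and $b$, the main part of $\Theta$ is quadratic in $n$, so $\sum_n\min(1,|\Theta|^{-1})\lesssim\sqrt M$. This case contributes $O(M^{\frac12-4\sigma}\log^2M)$.

**• Case 2: $\max(|a|,|b|)\sim K\gtrsim M$, with $K$ dyadic.** By symmetry, assume $|a|\sim K$. For fixed $n$ and $b$, the main part of $\Theta$ is quadratic in $a$. Thus $|\Theta|\ge K$ except for $O(\sqrt K)$ values of $a$, and
$$\sum_{|a|\sim K}\frac{|f_{n+a}f_{n+a+b}|}{|a|}\min(1,|\Theta|^{-1})\lesssim K^{-\frac12-\sigma}.$$
Moreover, $\sum_{b\ne0}|f_{n+b}|/|b|\lesssim M^{-\sigma}\log M$ and $\sum_{n\in\Lambda}|f_{k-n}|\lesssim M^{1-\sigma}$. Summing over $K$ gives $O(M^{\frac12-3\sigma}\log M)$.

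All the exponents are negative when $\sigma>\frac16$ and $\varepsilon$ is small. This proves (3.10). ∎

## 4. On the initial data

In this section, all functions are real and have mean zero, except for the exponentials below.

### 4.1. Inversion of the Miura map

We have $\mathcal M(X+Y)=X'+\Pi X^2-\Xi$ exactly when
$$Y'+\Pi(2XY+Y^2)+\Xi=0.\tag{4.1}$$
We treat $(X,\Xi)$ as an enhanced data set. The exponential change of unknown used below is familiar from the parabolic Anderson model [HL]. Given $\frac14<\sigma\le\frac25$, put
$$\|(X,\Xi)\|_{\mathcal X}=\sup_n\langle n\rangle^\sigma|\widehat X(n)|+\|X\|_{W^{-1/4,\infty}}+\sup_k\langle k\rangle^{-1/20}|\widehat\Xi(k)|.$$
This norm controls that of $H^{-2/5}\times H^{-3/5}$.

**Lemma 4.1.** (i) *For smooth $X$ and $\Xi$, equation (4.1) has a unique smooth solution $Y=\mathcal Y(X,\Xi)$. The map $\mathcal Y$ is bounded and Lipschitz from bounded subsets of $H^{-2/5}\times H^{-3/5}$ to $H^{2/5}$. It therefore extends to that space, and the extension solves (4.1).*

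(ii) *For $l=0,1$, let $X_l$ be smooth with $\|(X_l,\Pi X_l^2)\|_{\mathcal X}\le R$, and put $Y_l=\mathcal Y(X_l,\Pi X_l^2)$. Then*
$$|\widehat Y_l(n)|\lesssim\langle n\rangle^{\sigma-1},\qquad\|Y_1-Y_0\|_{H^{1-\sigma}}\lesssim\|X_1-X_0\|_{H^\sigma}.$$

*Proof.* (i) Let $\psi>0$ be the periodic ground state of $-\partial_x^2+X'+\Pi X^2-\Xi$. Then $Y=\psi'/\psi-X$ solves (4.1).

To bound a solution, write $Y'+2XY+Y^2+\Xi=c$ with $c$ constant. Put $E=e^{2\partial_x^{-1}X}$ and $h=e^{\partial_x^{-1}Y}$. The functions $E^{\pm1}$ are bounded in $H^{3/5}\subset L^\infty$, and
$$(EY)'=E(c-Y^2-\Xi),\qquad(EYh^2)'=Eh^2(c+Y^2-\Xi).$$
Integrate the second identity. By (2.2) and interpolation,
$$c\int Eh^2=-\int E(h')^2+\int Eh^2\Xi\le-C^{-1}\|h'\|_{L^2}^2+C\|h\|_{H^{3/5}}^2\le C'\|h\|_{L^2}^2.$$
Thus $c$ is bounded above. Integrating the first identity then bounds $|c|$ and $\|Y\|_{L^2}$. Since $L^1\subset H^{-3/5}$, the same identity bounds $EY$ in $H^{2/5}$. By (2.2), it also bounds $Y$ in $H^{2/5}$.

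The difference $V=Y_1-Y_0$ of two solutions satisfies
$$V'+bV=c_1+F,\qquad b=2X_1+Y_0+Y_1,\qquad F=2(X_0-X_1)Y_0+\Xi_0-\Xi_1,$$
with $c_1$ constant. Put $J=e^{\partial_x^{-1}b}$, so that $J^{\pm1}$ are bounded in $H^{3/5}$. Then $(JV)'=J(c_1+F)$. This gives
$$c_1=-\int JF\Big/\int J,\qquad JV=c_2+\partial_x^{-1}\big(J(c_1+F)\big),$$
where $c_2$ is determined by $\int V=0$. Hence $\|V\|_{H^{2/5}}\lesssim\|F\|_{H^{-3/5}}$. With (2.2), this proves uniqueness and the Lipschitz bound.

(ii) We have $Y_l'=-\Pi X_l^2-\Pi((2X_l+Y_l)Y_l)$. Since $H^{2/5}\subset W^{-1/4,\infty}$, the last term is bounded in $H^{-\sigma}$ by (2.3). This gives the pointwise bound.

Next, (2.3) gives $\|X_1^2-X_0^2\|_{H^{-\sigma}}\lesssim\|X_1-X_0\|_{H^\sigma}$. By part (i), the functions $r_l=X_l+Y_l$ therefore satisfy $\|r_1-r_0\|_{H^\sigma}\lesssim\|X_1-X_0\|_{H^\sigma}$. Finally, apply (2.3) to
$$(Y_1-Y_0)'=-\Pi\big((r_1+r_0)(r_1-r_0)\big).\qquad∎$$

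### 4.2. Convergence of the stochastic terms

The variables $\widetilde g_n=-i\operatorname{sgn}(n)g_n$ have the same joint law as the $g_n$. Let $a$ be a real, even, finitely supported sequence with $a_0=0$, and let $X=\sum a_n\widetilde g_ne_n$. For $k,l\ne0$, the variable $\widehat{X^2}(k)$ is centered, and Wick's theorem gives
$$\mathbb E\Big[\widehat{X^2}(k)\overline{\widehat{X^2}(l)}\Big]=2\delta_{k,l}\sum_na_n^2a_{k-n}^2.\tag{4.2}$$
For a cutoff $\chi$, put $X^\chi=\partial_x^{-1}\chi(D)u_0$ and $\mathbf X^\chi=(X^\chi,\Pi(X^\chi)^2)$. This corresponds to $a_n=\chi(n)|n|^{-\gamma}$.

**Lemma 4.2.** (i) *Let $\frac14<\sigma<\min(\gamma,\frac25)$ and $0<\varepsilon<\gamma-\sigma$. For all cutoffs $\chi,\chi'$ and all $q<\infty$,*
$$\big\|\|\mathbf X^\chi-\mathbf X^{\chi'}\|_{\mathcal X}\big\|_{L^q(\Omega)}\lesssim\sup_n\langle n\rangle^{-\varepsilon}|\chi(n)-\chi'(n)|.$$

(ii) *Let $\gamma\le\frac14$, fix an integer $j\ge0$, and put $X_N=C_N\partial_x^{-1}(\mathbf P_N-\mathbf P_j)u_0$. Then $\sup_n\langle n\rangle^{1/5}|\widehat X_N(n)|\to0$ almost surely, and $\Pi X_N^2\to\zeta$ in law in $H^{-3/5}$.*

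*Proof.* (i) Let $d$ be the supremum on the right, so that $|a_n-a_n'|\lesssim d|n|^{\varepsilon-\gamma}$. We may take $q$ large. For the first part of the norm, bound the supremum by the $\ell^q$ norm.

For the second part, choose $\frac12-\sigma<\beta<\frac14$. At each point, $\langle D\rangle^{-\beta}(X^\chi-X^{\chi'})$ is Gaussian with variance $O(d^2)$. The embedding $W^{-\beta,q}\subset W^{-1/4,\infty}$ gives the bound.

For the third part, the $k$th coefficient of the difference has variance
$$2\sum_n(a_na_{k-n}-a_n'a_{k-n}')^2\lesssim\|a-a'\|_{\ell^4}^2\lesssim d^2.$$
Apply the Wiener chaos estimate, and again bound the supremum by the $\ell^q$ norm.

(ii) Now $a_n=C_N|n|^{-\gamma}\mathbf 1_{j<|n|\le N}$. We have $2\sum a_n^4\to1$, and $\sup_n\langle n\rangle^\beta a_n\to0$ for every $\beta<\frac14$. The first claim follows, since almost surely $|g_n|=O(|n|^\varepsilon)$ for every $\varepsilon>0$.

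The total variation of $a$ is $O(\|a\|_{\ell^\infty})$. Hence $\|a-a(\cdot-k)\|_{\ell^4}\to0$ for each $k$, and (4.2) tends to $\delta_{k,l}$.

A real linear combination of the real and imaginary parts of finitely many $\widehat{X_N^2}(k)$, $k\ne0$, is a centered Gaussian quadratic form. Its matrix is banded with entries $O(\|a\|_{\ell^\infty}^2)$, so its operator norm tends to zero. After diagonalization, Lindeberg's theorem shows that it is asymptotically Gaussian. (One may also use the fourth moment theorem, as in [H, LLOT].)

Finally, (4.2) is at most $1$. Thus $\mathbb E\|\Pi X_N^2\|_{H^{-11/20}}^2$ is bounded, which gives tightness in $H^{-3/5}$. ∎

## 5. Proof of Theorem 1.1

Here $\frac14<\gamma\le\frac12$. Fix $\frac14<\sigma<\min(\gamma,\frac25)$, and put $\delta=\frac12(\sigma-\frac14)$. For a cutoff $\chi$, define
$$r^\chi(t)=\mathcal S_t\big(X^\chi+\mathcal Y(\mathbf X^\chi)\big).$$
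By (2.5) and (4.1), we have $U[\chi(D)u_0]=\mathcal M(r^\chi)$. The following lemma is the main probabilistic step.

**Lemma 5.1.** *Given $R$ and $T$, there is $c>0$ such that*
$$\mathbb P\big(\|\mathbf X^\chi\|_{\mathcal X}\le R,\ |Q_{M,k}(r^\chi(t))|>M^{-\delta}\big)\le4\exp(-cM^{2\delta})$$
*for every cutoff $\chi$ and all $|t|\le T$, $k\ne0$, $M\ge2|k|$.*

*Proof.* Let $\chi$ be supported in $[-N,N]$, and condition on the moduli $|g_n|$. The phases $\phi=(\arg g_n)_{n=1}^N$ are then uniform on $\mathbb T^N$. Let $\mathcal G\subset\mathbb T^N$ be the set where $\|\mathbf X^\chi\|_{\mathcal X}\le R$, and write $Q(\phi)=Q_{M,k}(r^\chi(t))$.

**• Step 1: a Lipschitz bound on $\mathcal G$.** Take two points of $\mathcal G$ at distance $d$, with lifts $\phi$ and $\phi+\beta$, where $\|\beta\|_{\ell^2}=d$. Set $\beta_{-n}=-\beta_n$. Let $X_\tau$ be the function $X^\chi$ with phases $\phi+\tau\beta$. For $l=0,1$, let $Y_l=\mathcal Y(X_l,\Pi X_l^2)$.

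The segment between the two points may leave $\mathcal G$. We therefore interpolate $Y$ linearly, and set
$$Y_\tau=(1-\tau)Y_0+\tau Y_1,\qquad\varphi_\tau=X_\tau+Y_\tau.$$
The moduli $|\widehat X_\tau(n)|\le R\langle n\rangle^{-\sigma}$ do not depend on $\tau$. With $V=Y_1-Y_0$, Lemma 4.1 (ii) gives
$$|\widehat Y_\tau(n)|\lesssim\langle n\rangle^{\sigma-1},\qquad\|V\|_{H^{1-\sigma}}\lesssim\|X_1-X_0\|_{H^\sigma}\lesssim d.$$
In particular, $\varphi_\tau\in\mathcal K_{R_1}^\sigma$ for some $R_1=R_1(R)$.

The derivative $v=\partial_\tau\varphi_\tau$ has coefficients $\widehat v(n)=i\beta_n\widehat X_\tau(n)+\widehat V(n)$. Hence $\|v\|_{H^\sigma}\lesssim d$. Since $i\beta_n|\widehat X_\tau(n)|^2$ is purely imaginary,
$$\begin{aligned}\langle n\rangle\big|\operatorname{Re}\big(\overline{\widehat\varphi_\tau(n)}\,\widehat v(n)\big)\big|&\le\langle n\rangle|\beta_n\widehat X_\tau(n)\widehat Y_\tau(n)|+\langle n\rangle|\widehat\varphi_\tau(n)\widehat V(n)|\\&\lesssim|\beta_n|+\langle n\rangle^{1-\sigma}|\widehat V(n)|.\end{aligned}$$
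The right side is $O(d)$ in $\ell^2$. Integrating Proposition 3.5 in $\tau$, we obtain
$$\|\mathcal S_t\varphi_1-\mathcal S_t\varphi_0\|_{\mathcal FL^{4/3}}\lesssim_Td.$$

By Proposition 3.1, the coefficients of $\mathcal S_t\varphi_l$ with $|n|\ge M/2$ have $\ell^4$ norm $O(M^{-2\delta})$. Hölder's inequality now gives
$$|Q(\phi+\beta)-Q(\phi)|\lesssim_TM^{-2\delta}d.\tag{5.1}$$

**• Step 2: symmetry and concentration.** Let
$$A_\pm=\{\phi\in\mathcal G:\pm\operatorname{Re}Q(\phi)\ge\tfrac12M^{-\delta}\}.$$
The shift $\phi_n\mapsto\phi_n+n\pi/k$ translates $X^\chi$, and hence $r^\chi(t)$, by $\pi/k$. It preserves $\mathcal G$ and the uniform measure, and it sends $Q$ to $-Q$. Thus $\mathbb P(A_+)=\mathbb P(A_-)$.

By (5.1), these sets are at distance $\gtrsim_TM^\delta$. Lemma 2.2 gives $\mathbb P(A_\pm)\le\exp(-cM^{2\delta})$. The same argument applies to $\operatorname{Im}Q$. Integrating over the moduli completes the proof. ∎

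*Proof of Theorem 1.1.* (i) Write $\mathbf X_N$ for $\mathbf X^\chi$ with $\chi=\mathbf 1_{[-N,N]}$. Write $r_{N,\lambda}$ for $r^\chi$ with $\chi=\lambda\mathbf 1_{[-N,N]}$.

By Lemma 4.2 (i), $\mathbf X_N$ converges in every $L^q(\Omega;\mathcal X)$ at the rate $N^{-\varepsilon}$. By the Borel–Cantelli lemma, almost every sample therefore lies in one of the events
$$\Omega_R=\big\{\|\mathbf X_N\|_{\mathcal X}\le R\text{ and }\|\mathbf X_N-\mathbf X_{N'}\|_{\mathcal X}\le RN^{-\varepsilon/2}\text{ for all }N'\ge N\ge1\big\}.$$
Fix $R,T\in\mathbb N$ and work on $\Omega_R$. By Lemma 4.1 and Proposition 3.1, all the functions $r_{N,\lambda}(t)$ lie in one set $\mathcal K_{R'}^\sigma$. Lemmas 4.1 and 3.4 give
$$\|r_{N,\lambda}(t)-r_{N',\lambda'}(t')\|_{\mathcal FL^4}\lesssim_T\big(N^{-\varepsilon/2}\mathbf 1_{N'>N}+|\lambda-\lambda'|+|t-t'|\big)^\vartheta\tag{5.2}$$
for $N'\ge N$ and $|t|,|t'|\le T$.

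On $\mathcal K_{R'}^\sigma$, the function $Q_{M,k}$ is $O(M)$-Lipschitz for the $\mathcal FL^4$ norm. Fix a large integer $L$. Replace $N$ by $\min(N,M^L)$, and $(t,\lambda)$ by a nearest point of $M^{-L}\mathbb Z^2$. By (5.2), this changes $Q_{M,k}(r_{N,\lambda}(t))$ by at most $M^{-\delta}$ for large $M$.

The number of remaining choices of $(N,\lambda,t,k)$ is polynomial in $M$. Lemma 5.1 and the Borel–Cantelli lemma therefore give an almost surely finite $M_0$ such that
$$\sup_{N,\ \lambda\in[0,1],\ |t|\le T}|Q_{M,k}(r_{N,\lambda}(t))|\le2M^{-\delta}\qquad\text{for }M\ge\max(M_0,2|k|).\tag{5.3}$$
By (2.1), (5.2), and (5.3), each Fourier coefficient of $\mathcal M(r_{N,\lambda}(t))$ converges, uniformly in $\lambda$ and $|t|\le T$. We also obtain, with a random constant $C$,
$$\big|\widehat{r_{N,\lambda}^2}(t,k)\big|\le C|k|^{1-2\sigma},\qquad k\ne0.\tag{5.4}$$

Choose $\sigma'$ with $\max(\sigma,s+\frac32)<\sigma'<\gamma$. Almost surely, $\sup_n|n|^{\sigma'-\gamma}|g_n|<\infty$. By Lemma 4.1 (ii) and Proposition 3.1, all $r_{N,\lambda}(t)$ then lie in one random set $\mathcal K_{R''}^{\sigma'}$. Together with (5.4), this bounds the $k$th coefficient of $\mathcal M(r_{N,\lambda}(t))$ by $C|k|^{1-\sigma'}$. Dominated convergence gives the claimed convergence in $C([-T,T];H^s)$. Clearly $u(0)=u_0$.

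Finally, let $r(t)$ be the limit of $r_{N,1}(t)$ in $\mathcal FL^4$. Then $r(0)\in\partial_x^{-1}u_0+H^{2/5}$, so $r(0)\notin L^2$ almost surely. The moduli $|z_n(r(t))|$ are constant in time. Since $\Phi$ is injective and $\Phi(L^2)=\ell^2$, it follows that $r(t)\notin L^2$ for every $t$. On the other hand, (5.4) shows that $u(t)-\partial_xr(t)\in H^{-1}$. Hence $u(t)\notin H^{-1}$.

(ii) By Lemma 4.2 (i), $\mathbf X^{\chi_j}$ is bounded in $L^2(\Omega;\mathcal X)$, and $\mathbf X^{\chi_j}-\mathbf X_j\to0$ there. By Lemmas 4.1 and 3.4, $r^{\chi_j}-r_{j,1}\to0$ in probability in $C([-T,T];\mathcal FL^4)$.

On the event $\{\|\mathbf X^{\chi_j}\|_{\mathcal X}\le R\}$, apply the grid argument in $t$ alone. It shows that the analogue of (5.3) for $r^{\chi_j}$ fails with a probability that tends to zero as $M_0\to\infty$, uniformly in $j$. The bound in $\mathcal K_{R''}^{\sigma'}$ is also uniform in $j$. The conclusion follows from (2.1), as in part (i). ∎

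## 6. Proofs of Theorems 1.2 and 1.4

*Proof of Theorem 1.2.* Let $X_N$ be as in Lemma 4.2 (ii), and put $\Xi_N=\Pi X_N^2$. The theorem is the case $j=0$, but we allow any fixed $j$ for use below. Set
$$r_N=\lambda X_N+Y_N,\qquad Y_N=\mathcal Y(\lambda X_N,\lambda^2\Xi_N-f).$$
Then $\mathcal M(r_N)=f+\lambda X_N'$ is the prescribed initial datum.

By the Skorokhod representation theorem, we may assume that both convergences in Lemma 4.2 (ii) hold almost surely. By Lemma 4.1 (i), $Y_N$ then converges in $H^{2/5}$ to
$$Y=\mathcal Y(0,\lambda^2\zeta-f),\qquad\text{and}\qquad\mathcal M(Y)=f-\lambda^2\zeta.$$
The functions $r_N$ and $\mathbf P_NY$ lie in one random set $\mathcal K_R^{1/5}$, and $r_N-\mathbf P_NY\to0$ in $\mathcal FL^6$. Proposition 3.6 gives
$$U[\mathcal M(r_N)]-U[\mathcal M(\mathbf P_NY)]\longrightarrow0\quad\text{in }\mathcal H.$$
Since $Y\in L^2$, we have $\mathcal M(\mathbf P_NY)\to\mathcal M(Y)$ in $H^{-1}$. By [KT], the second term converges to $U[f-\lambda^2\zeta]$. This proves the theorem, because $-\zeta$ and $\zeta$ have the same law. ∎

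*Proof of Corollary 1.3.* Fix $j\ge1$, and take $\zeta$ independent of $u_0$. Choose $\lambda$ so large that $v=U[\mathbf P_ju_0+\lambda^2\zeta]$ satisfies $|\widehat v(0,1)|>j$ with probability greater than $1-2^{-j}$. Since $v$ is continuous in time, there is $\eta\in C_c^\infty((0,1/j))$, non-negative and of integral $1$, such that
$$\mathbb P\Big(\Big|\int_{\mathbb R}\eta(t)\widehat v(t,1)\,dt\Big|>j\Big)>1-2^{-j}.$$

Consider the cutoff
$$\chi_j=\mathbf 1_{|n|\le j}+\lambda C_N\mathbf 1_{j<|n|\le N},$$
where $N$ is so large that $\lambda C_N\le1$. Condition on $f=\mathbf P_ju_0$. The preceding proof shows that $U[\chi_j(D)u_0]\to v$ in law as $N\to\infty$. For large $N=N_j$, the displayed inequality therefore holds with $u_j$ in place of $v$. The Borel–Cantelli lemma finishes the proof. ∎

*Proof of Theorem 1.4.* The initial datum is exactly $\mathcal M(X^{\chi_j})$. Choose $\frac16<\sigma<\min(\gamma,\frac15)$. Almost surely, there is $R$ such that $|g_n||n|^{-\gamma}\le R\langle n\rangle^{-\sigma}$ for all $n\ne0$. Then $X^\chi\in\mathcal K_R^\sigma$ for every cutoff $\chi$. By dominated convergence, $X^{\chi_j}\to\partial_x^{-1}u_0$ in $\mathcal FL^6$ whenever $\chi_j\to1$ pointwise. The theorem follows from Proposition 3.6. ∎
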